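\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{namedtheorem}[1]
 {\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oo}{^\circ}

\begin{document}

\title{Weyl groups and involutions\\ in linear groups of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
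We study simple groups of finite Morley rank that are linear as abstract groups, over any field and with no definability assumption. We show that such a group is algebraic as soon as it has an involution, a nontrivial Weyl group, or a nonabelian Borel subgroup.
\end{abstract}

\section{Introduction}

The \emph{Cherlin--Zilber conjecture} asserts that an infinite simple group of finite Morley rank is an algebraic group over an algebraically closed field. It is a theorem in even and mixed type \cite{ABC}, and is open in general; see \cite{Tent} for a recent account.

Much of the difficulty lies with small groups. Let $G$ be a minimal connected simple group of degenerate type, and let $W=N(T)/C(T)$ be its Weyl group, where $T$ is a maximal decent torus. Burdges and Deloro \cite{BD} proved that $W$ is cyclic, and that every prime dividing $|W|$ is the characteristic of a bad field interpreted in $G$. One expects that $W=1$. But bad fields of positive characteristic have been excluded only under unproved hypotheses in number theory \cite{Wag03,HW}, and the case $W\neq1$ survives in the later analysis of \cite{ABF}. In odd type, Deloro and Jaligot \cite{DJ} were left with three nonalgebraic configurations.

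We show that none of this happens in a simple group, small or not, which has a nontrivial finite-dimensional representation.

\begin{namedtheorem}{Theorem \ref{thm:main}}
Let $G$ be an infinite simple group of finite Morley rank which is isomorphic to a subgroup of $\GL_n(L)$ for some field $L$. Then either $G$ is an algebraic group over an algebraically closed field, or all of the following hold:
\begin{enumerate}[(i)]
\item $G$ has no involutions;
\item $G$ has no unipotent torsion, and its Weyl group is trivial;
\item the Borel subgroups of $G$ are abelian, divisible and conjugate.
\end{enumerate}
\end{namedtheorem}

\noindent Neither $L$ nor the representation is assumed to be definable, and the characteristic is arbitrary. Thus the algebraicity conjecture holds for all linear groups with involutions. For small groups one obtains the following.

\begin{namedtheorem}{Corollary \ref{cor:minimal}}
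A linear minimal connected simple group of finite Morley rank is either $\PSL_2(K)$ with $K$ algebraically closed, or a bad group with abelian Borel subgroups and trivial Weyl group.
\end{namedtheorem}

Earlier work concerns \emph{definably} linear groups, that is, definable subgroups of $\GL_n(K)$ for a field $K$ of finite Morley rank. Poizat \cite{Poi01} proved that the simple ones are algebraic in positive characteristic, using Wagner's theorem on such fields \cite{Wag01}. In characteristic zero, Poizat and Mustafin \cite{Poi01,Mus} described a hypothetical counterexample, and Borovik and Burdges \cite{BB} showed that it has no involutions. These arguments use that Zariski closed sets are definable. Without this hypothesis, the only earlier result of this kind known to us is the theorem of Mustafin and Poizat \cite{MP} on $2\times2$ matrices.

Our substitute for definability is an inequality between Morley rank and Zariski dimension. It is an analog of the Larsen--Pink inequality \cite{LP}, and its proof follows the model-theoretic version of Hrushovski and Wagner \cite{HW}, adapted to closed sets that are not definable. It shows that $G$ meets many closed subgroups of its Zariski closure in definable groups of the largest possible rank. Starting from an involution we find in this way a product of groups of type $A_1$, then a parabolic subgroup, and finally a definable field. As in \cite{LP}, the field comes from the action of a torus on a unipotent group.

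We stop short of two natural goals. First, nothing is proved about nonlinear groups, so the triviality of $W$ in degenerate type remains open in general. Second, we do not exclude the second alternative of the theorem.

In \S\ref{sec:lit} we collect the results that we quote. The comparison of rank and dimension occupies \S\ref{sec:rank}. Groups with involutions are identified in \S\ref{sec:inv}, and degenerate type is treated in \S\ref{sec:deg}.

\section{Literature}\label{sec:lit}

Standard material from \cite{BN} and \cite{Hum} is used freely, notably Zilber's indecomposability theorem and the lifting of torsion from definable quotients.

\subsection{Groups of finite Morley rank}

For a prime $q$, a \emph{$q$-torus} is a divisible abelian $q$-group, and a \emph{$q$-unipotent} group is a definable connected nilpotent $q$-group of bounded exponent. A group has \emph{no unipotent torsion} if it has no nontrivial $q$-unipotent subgroup for any $q$. A \emph{decent torus} is the definable hull of a divisible abelian torsion group. A \emph{Borel subgroup} is a maximal definable connected solvable subgroup.

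\begin{fact}[\cite{BBC,ABC}]\label{f:even}
Let $G$ be a connected group of finite Morley rank with an involution. Then its Sylow $2$-subgroups are infinite. If they have bounded exponent and $G$ is simple, then $G$ is algebraic.
\end{fact}

\begin{fact}[{\cite[Theorem 3 and \S5]{BC}}]\label{f:BC}
Let $G$ be a connected group of finite Morley rank.
\begin{enumerate}[(a)]
\item If $G$ has no nontrivial $2$-unipotent subgroup, then every involution lies in a $2$-torus.
\item If $G$ has neither unipotent torsion nor involutions, then its Weyl group is trivial.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{MP}]\label{f:MP}
Let $L$ be algebraically closed. A Zariski dense subgroup of $\PGL_2(L)$ which has finite Morley rank is isomorphic to $\PGL_2(k)$ for some algebraically closed subfield $k$.
\end{fact}

\begin{fact}[{Zilber; \cite[Theorem 9.1]{BN}}]\label{f:field}
In a structure of finite Morley rank, let an infinite connected abelian group $S$ act definably and faithfully on an infinite abelian group $A$ which has no proper infinite definable $S$-invariant subgroup. Then the ring of endomorphisms of $A$ generated by $S$ is a definable algebraically closed field $K$, and $A$ has dimension one over $K$.
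\end{fact}

\begin{fact}[{\cite[Theorem 4.13]{Poi87}}]\label{f:Weil}
A group interpretable in a pure algebraically closed field $K$ is isomorphic to an algebraic group over $K$.
\end{fact}

\subsection{Algebraic groups}

From now on $L$ is algebraically closed. Linear algebraic groups over $L$ are identified with their $L$-points and written in boldface. Reductive groups are connected, and $R(\cdot)$ and $R_u(\cdot)$ denote the radical and the unipotent radical.

\begin{fact}[\cite{Lus}]\label{f:Lusztig}
A reductive group has finitely many conjugacy classes of unipotent elements.
\end{fact}

\begin{fact}[\cite{Vus,Ric}]\label{f:Vust}
Let $i$ be a noncentral involution of a semisimple group $\bb H$, in characteristic not $2$. For all $g$ in a dense open subset of $\bb H$, the element $x=i\cdot i^g$ is semisimple and $x^2\neq1$.
\end{fact}

\noindent Indeed a maximal torus among those inverted by $i$ is nontrivial, and its conjugates under $C(i)\oo$ are dense in $i\cdot i^{\bb H}$.

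\begin{fact}[{\cite{BT}, \cite[\S30.3]{Hum}}]\label{f:BT}
Let $\bb U$ be a closed connected unipotent subgroup of a reductive group. If $\bb U=R_u(N(\bb U))$, then $N(\bb U)$ is parabolic.
\end{fact}

\begin{fact}\label{f:ABS}
Let $\bb P$ be a proper parabolic subgroup of a simple group $\bb G$, in characteristic not $2$, with Levi subgroup $\bb M$. Let $\bb Z$ be the last nontrivial term of the lower central series of $R_u(\bb P)$. Then $\bb Z$ is a direct product of root subgroups, and one of the following holds.
\begin{enumerate}[(a)]
\item $Z(\bb M)$ acts on the vector group $\bb Z$ by scalars, through a character which is nontrivial on $Z(\bb M)\oo$.
\item $\bb G$ has type $G_2$, the characteristic is $3$, $\bb P$ is a Borel subgroup, and $\bb Z=\bb U_{2\alpha+\beta}\times\bb U_{3\alpha+2\beta}$, where $\alpha$ and $\beta$ are the short and long simple roots.
\end{enumerate}
\end{fact}

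\begin{proof}
Outside type $G_2$ in characteristic $3$, the group $\bb Z$ is the product of the root subgroups of maximal level \cite{ABS}, and these roots agree with the highest root on $Z(\bb M)$. In the remaining case the commutator relations give $\bb Z=\bb U_{2\alpha+\beta}$ and $\bb Z=\bb U_{3\alpha+2\beta}$ for the two maximal parabolic subgroups, and the product of these two groups for the Borel subgroup.
\end{proof}

\section{Rank and dimension}\label{sec:rank}

A \emph{dense pair} $(G,\bb G)$ consists of a simple adjoint algebraic group $\bb G$ over $L$ and a Zariski dense subgroup $G$, which carries a structure of connected group of finite Morley rank. Throughout this section we fix a dense pair and put
\[ \eps:=\rk G/\dim\bb G. \]
The words \emph{definable}, \emph{generic} and \emph{degree} refer to the structure on $G$ alone. The words \emph{closed} and \emph{dense}, and the closure $\ov X$, refer to the Zariski topology. We write $X\oo$ for the connected component of a definable group, and $\bb X\oo$ for the identity component of a closed one.

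\subsection{The inequality}

Call a definable set $X\subseteq G^n$ \emph{reduced} if it has degree one and all its generic definable subsets are dense in $\ov X$. We record three properties.

Every nonempty definable set has a reduced subset of the same rank: take a subset of that rank and of degree one whose closure is minimal. A product $X\times Y$ of reduced sets is reduced, because a generic subset has generic fibers over a generic subset of $X$. Finally a connected definable subgroup is reduced, because the smallest closure of a generic subset is invariant under translation.

A \emph{word map} is a map $\bb G^n\to\bb G^m$ whose coordinates are group words with coefficients in $G$. It is a morphism, and its restriction to $G^n$ is definable.

\begin{lemma}\label{lem:fiber}
Let $X\subseteq G^n$ be reduced and let $f$ be a word map. Then there are a reduced set $Z\subseteq f(X)$, dense in $\ov{f(X)}$, and a fiber $F$ of $f|_X$, such that
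\[ \rk X=\rk Z+\rk F \quad\text{and}\quad \dim\ov F\leq\dim\ov X-\dim\ov Z. \]
\end{lemma}

\begin{proof}
Partition $f(X)$ into finitely many definable sets of degree one, over each of which the fibers of $f|_X$ have constant rank. One of them, say $Z$, has generic preimage in $X$, and then all fibers over $Z$ have rank $\rk X-\rk Z$. Any generic definable subset of $Z$ has generic, hence dense, preimage in $X$. So it is dense in $\ov{f(X)}$, and $Z$ is reduced.

Let $\bb Z_0$ be a component of $\ov Z$ of maximal dimension. A component of $\ov X$ either dominates $\bb Z_0$, or has an image that misses a dense open subset of $\bb Z_0$. So over a dense open subset of $\bb Z_0$ the fibers of $f|_{\ov X}$ have dimension at most $\dim\ov X-\dim\ov Z$. This subset meets $Z$.
\end{proof}

\begin{proposition}\label{prop:LP}
For every nonempty definable $X\subseteq G^n$ one has $\rk X\leq\eps\dim\ov X$.
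\end{proposition}

\begin{proof}
Let $\eps^*$ be the largest of the finitely many ratios $\rk X/\dim\ov X$, for $X$ an infinite definable subset of $G$. Then $\rk X\leq\eps^*\dim\ov X$ for all nonempty definable $X\subseteq G^n$. Indeed we may take $X$ reduced, and argue by induction on $n$, applying Lemma \ref{lem:fiber} to the projection to $G^{n-1}$. It remains to prove that $\eps^*\leq\eps$.

Among the infinite reduced sets $X\subseteq G$ with $\rk X=\eps^*\dim\ov X$, choose one with $d:=\dim\ov X$ maximal. If $\ov X=\bb G$ we are done. So suppose not, and let $\bb V$ be a component of $\ov X$ of dimension $d$.

The set of $g\in\bb G$ with $\dim\ov{\bb Vg\bb V}>d$ is open, by semicontinuity of fiber dimension. If it were empty, we would have $vg\bb V=v'g\bb V$ for all $v,v'\in\bb V$ and $g\in\bb G$. The left stabilizer of $\bb V$ would then contain a nontrivial conjugacy class, and so would equal $\bb G$, which is absurd. Hence this open set contains an element $g$ of $G$.

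Apply Lemma \ref{lem:fiber} to $X\times X$ and $(x,y)\mapsto xgy$. We get a reduced set $Z\subseteq G$ with $\dim\ov Z>d$ and
\[ \rk Z=2\rk X-\rk F\geq2\eps^*d-\eps^*(2d-\dim\ov Z)=\eps^*\dim\ov Z. \]
This contradicts the choice of $X$.
\end{proof}

Feeding the inequality back into Lemma \ref{lem:fiber} gives a lower bound.

\begin{corollary}\label{cor:image}
If $X$ is reduced with $\rk X=\eps\dim\ov X$, and $f$ is a word map, then $\rk f(X)=\eps\dim\ov{f(X)}$.
\end{corollary}

\begin{lemma}\label{lem:CN}
Let $X$ be a definable subgroup of $G$ with $\rk X=\eps\dim\ov X$.
\begin{enumerate}[(a)]
\item For any $A\subseteq G$ one has $\rk C_X(A)=\eps\dim C_{\ov X}(A)$.
\item If $X$ is connected, then $\rk N_G(X)=\eps\dim N_{\bb G}(\ov X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may replace $A$ by a finite tuple $a$ with the same centralizer in $\bb G$. Proposition \ref{prop:LP} gives $\rk a^X\leq\eps\dim a^{\ov X}$ and $\rk C_X(a)\leq\eps\dim C_{\ov X}(a)$. The sum of these inequalities is an equality, so both are.

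(b) One inequality holds because $N_G(X)\leq N_{\bb G}(\ov X)$. For the other, fix $m>\rk G$ and let $Y\subseteq G^m$ be the set of $m$-tuples that lie in some $G$-conjugate of $X$. Since $X$ is connected, the $m$-tuples from $X$ that lie in a second conjugate form a set of rank at most $\rk G+m(\rk X-1)<m\rk X$. Therefore
\[ \rk Y=\rk G-\rk N_G(X)+m\rk X. \]
On the other hand $\dim\ov Y\leq\dim\bb G-\dim N_{\bb G}(\ov X)+m\dim\ov X$. Now apply Proposition \ref{prop:LP} to $Y$.
\end{proof}

\subsection{Full subgroups}

A closed connected subgroup $\bb H\leq\bb G$ is \emph{full} if it contains a definable subset of $G$ of rank $\eps\dim\bb H$.

\begin{lemma}\label{lem:full}
A full subgroup $\bb H$ contains a connected definable subgroup $H$ of rank $\eps\dim\bb H$. This group is dense in $\bb H$, and it contains every connected definable subgroup of $G$ that lies in $\bb H$.
\end{lemma}

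\begin{proof}
Let $D\subseteq\bb H$ be definable of degree one and rank $r=\eps\dim\bb H$. By Proposition \ref{prop:LP}, $\rk DD^{-1}\leq r$. Considering the fibers of $(a,b)\mapsto ab^{-1}$ on $D\times D$, we see that $\{g\in G:\rk(gD\cap D)=r\}$ has rank $r$. This is a definable subgroup contained in $DD^{-1}$. Its connected component $H$ is dense in $\bb H$ by Proposition \ref{prop:LP}. If $H_1\leq\bb H$ is definable and connected, then $\rk HH_1\leq\rk H$, so $H_1\leq H$.
\end{proof}

We keep this notation: if a boldface letter denotes a full subgroup, the same letter in italics denotes its definable group. By uniqueness, $H$ is normalized by $G\cap N(\bb H)$.

\begin{lemma}\label{lem:gen}
Consider a family of word maps into $\bb G$, each restricted to a direct product of full subgroups and having $1$ in its image. Then the subgroup generated by their images is full.
\end{lemma}

\begin{proof}
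This subgroup is closed and connected, and it is the image of a finite pointwise product of the given maps and their inverses \cite[\S7.5]{Hum}. Apply Corollary \ref{cor:image}.
\end{proof}

In particular, a subgroup generated by full subgroups is full, and so is the commutator of two full subgroups. So is the subgroup $[x,\bb H]$ generated by the commutators $[x,h]$ with $h\in\bb H$, whenever $x\in G$ and $\bb H$ is full.

Some care is needed with centralizers and normalizers, since the closure of a connected definable group could be disconnected. We shall often use that a divisible subgroup of a closed group lies in its identity component.

\begin{lemma}\label{lem:tori}
Let $\bb X$ be a closed subgroup containing a definable subgroup $Y$ of rank $\eps\dim\bb X$. Suppose that $\bb H:=\bb X\oo$ is reductive, or contains a maximal torus of $\bb G$. Then $\bb H$ is full and has a full maximal torus. Any two such tori are conjugate under $H$.
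\end{lemma}

\begin{proof}
By Proposition \ref{prop:LP}, $Y\cap\bb H$ is dense in $\bb H$. Under either hypothesis, the elements of $\bb H$ whose connected centralizer in $\bb H$ is a maximal torus contain a dense open set; call them regular. Take a regular $y\in Y\cap\bb H$ and put $\bb S=C_{\bb H}(y)\oo$.

By Lemma \ref{lem:CN}(a), the group $S=C_Y(y)\oo$ has rank $\eps\dim\bb S$. It is connected, and $S\cap\bb S$ has finite index in it. So $S$ is abelian with finite $n$-torsion for each $n$, and hence divisible. Thus $S\leq\bb S$, and $\bb S$ is full. The conjugates of $\bb S$ under $Y\cap\bb H$ generate $\bb H$, which is therefore full by Lemma \ref{lem:gen}.

If $\bb S_1$ and $\bb S_2$ are full maximal tori of $\bb H$, then $S_1^H$ and $S_2^H$ are generic in $H$, by Corollary \ref{cor:image}. Their intersection is generic, hence dense, and so contains a regular element. This element lies in only one maximal torus of $\bb H$.
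\end{proof}

Together with Lemma \ref{lem:CN}(a), this gives the following.

\begin{corollary}\label{cor:cent}
If $\bb H$ is full, $A\subseteq G$, and $C_{\bb H}(A)\oo$ is reductive, then $C_{\bb H}(A)\oo$ is full.
\end{corollary}

\begin{remark}\label{rem:adjoint}
Let $\bb H$ be full and semisimple. The map from $\bb H$ to its adjoint group has finite fibers, so the inequality of Proposition \ref{prop:LP} holds for the dense subgroup $H/Z(H)$ of the adjoint group, with the same $\eps$. The results from Corollary \ref{cor:image} to Corollary \ref{cor:cent} used only this inequality and the fact that $\bb G$ is reductive. So they hold there too.
\end{remark}

\subsection{Radicals}

\begin{lemma}\label{lem:ss}
Let $H$ be a connected group of finite Morley rank which is dense in a product $\bb H_1\times\dots\times\bb H_k$ of simple adjoint groups. Then $H$ is a direct product of definable simple groups. Their closures are the subproducts $\prod_{j\in I}\bb H_j$, where $I$ runs over the blocks of a partition of $\{1,\dots,k\}$. The factor corresponding to $I$ projects injectively to $\bb H_j$ for each $j\in I$.
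\end{lemma}

\begin{proof}
First let $k=1$, so that $(H,\bb H_1)$ is a dense pair. If $1\neq x\in H$, then $[x,\bb H_1]=\bb H_1$. As in Lemma \ref{lem:gen}, the normal closure of $x$ contains a generic subset of $H$. So $H$ is simple.

In general $H$ has no nontrivial abelian normal subgroup. So a minimal nontrivial definable normal subgroup $S$ is connected and centerless, and $\ov S=\prod_{j\in I}\bb H_j$ for some $I$. Fix $j\in I$, and let $N$ be the kernel of $H\to\bb H_j$. It contains $C_H(S)$. The group $[N,S]$ is definable, normal in $H$, and contained in $N\cap S\neq S$. Hence it is trivial, and $N=C_H(S)$.

By the case $k=1$, the group $H/C_H(S)$ is simple. So $H=S\times C_H(S)$, and $S$ is simple and embeds in $\bb H_j$. As $C_H(S)$ is connected and dense in $\prod_{j\notin I}\bb H_j$, we conclude by induction.
\end{proof}

A dense subgroup of an algebraic group may well miss its unipotent radical. The next result says that, in our situation, this does not happen.

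\begin{proposition}\label{prop:radical}
Let $\bb P$ be a full subgroup containing a maximal torus of $\bb G$, and let $\sigma$ be the solvable radical of $P$. Then $\ov\sigma\oo=R(\bb P)$, and $R_u(\bb P)$ is full.
\end{proposition}

\begin{proof}
Let $\pi:\bb P\to\bb H_1\times\dots\times\bb H_k$ be the map onto the adjoint semisimple quotient. Write $d_j$ and $r_j$ for the dimensions of $\bb H_j$ and of its maximal tori. Since $P$ is dense, $\sigma=P\cap\ker\pi$. So Lemma \ref{lem:ss} applies to $\pi(P)\cong P/\sigma$. Let $S$ be one of its simple factors and $I$ the corresponding block. We shall prove that
\begin{equation}\label{eq:S}
\rk S\leq\eps\sum_{j\in I}d_j .
\end{equation}

Choose $x\in P$ with $1\neq\pi(x)\in S$, and let $\bb N$ be the last term of the derived series of $[x,\bb P]$. It is full, perfect and normal in $\bb P$, and $\pi(\bb N)=\ov S$. So $\pi(N)$ is a nontrivial normal subgroup of $\pi(P)$ lying in $\ov S$, that is, $\pi(N)=S$. As $\bb N$ is perfect, its maximal tori have dimension $r:=\sum_{j\in I}r_j$.

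By Lemma \ref{lem:tori}, $\bb P$ has a full maximal torus $\bb T$. Then $\bb T_0=(\bb T\cap\bb N)\oo=C_{\bb N}(T)\oo$ is a maximal torus of $\bb N$, and it is full by Corollary \ref{cor:cent}. Fix $t\in T$ with $C_{\bb G}(t)\oo=\bb T$, and consider
\[ \bb N\times\bb T_0\to\bb Nt,\qquad (n,s)\mapsto(st)^n. \]
The fiber over $t$ has dimension $r$, since $t$ has finitely many conjugates in $\bb T$. So the map is dominant. By Corollary \ref{cor:image}, the $N$-conjugates of $T_0t$ are generic in $Nt$. Projecting to $S$, we find a set of rank at most $\eps r$ whose conjugates are generic in $S$.

Now fix $j\in I$. Proposition \ref{prop:LP}, for the dense pair $(S,\bb H_j)$, shows that every conjugacy class of $S$ has rank at most $(1-r_j/d_j)\rk S$. Therefore
\[ \rk S\leq\eps r+(1-r_j/d_j)\rk S, \qquad\text{that is,}\qquad r_j\rk S\leq\eps r d_j. \]
Summing over $j\in I$ gives \eqref{eq:S}.

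Summing \eqref{eq:S} over all factors gives $\rk\sigma\geq\eps\dim R(\bb P)$, and so $\ov\sigma\oo=R(\bb P)$ by Proposition \ref{prop:LP}. Finally $R_u(\bb P)$ is a product of root subgroups for $\bb T$, whence $R_u(\bb P)=[R(\bb P),\bb T]$. By density this group is generated by the $[y,\bb T]$ with $y\in\sigma\cap R(\bb P)$. So it is full by Lemma \ref{lem:gen}.
\end{proof}

\section{Involutions}\label{sec:inv}

This section proves the following.

\begin{theorem}\label{thm:inv}
Let $(G,\bb G)$ be a dense pair. If $G$ has an involution, then $G$ is an algebraic group over an algebraically closed field.
\end{theorem}

The group $G$ is simple by Lemma \ref{lem:ss}. In characteristic $2$ the $2$-elements of $\bb G$ have bounded order, and Fact \ref{f:even} applies. So for the rest of this section \emph{$G$ has an involution and $L$ does not have characteristic $2$}.

\subsection{Unipotent subgroups}

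\begin{proposition}\label{prop:unip}
Some full maximal torus of $\bb G$ normalizes a nontrivial full unipotent subgroup.
\end{proposition}

\begin{proof}
Choose a full reductive subgroup $\bb H$ of minimal dimension such that $H/Z(H)$ has an involution. Apply Lemma \ref{lem:ss} to $H/Z(H)$. Let $S$ be a simple factor with an involution, and let $y\in H$ lift a nontrivial element of $S$. Then $[y,\bb H]$ is full and reductive, and its definable group maps onto $S$ with central kernel. By minimality $[y,\bb H]=\bb H$. So $\bb H$ is semisimple and $H/Z(H)$ is simple.

In the next three claims we work in the adjoint quotient, as Remark \ref{rem:adjoint} allows. We still write $(H,\bb H)$ for it, and all centralizers are taken in $\bb H$. A proper full reductive subgroup $\bb E$ of the quotient is the image of a full reductive subgroup of smaller dimension upstairs, by Lemma \ref{lem:tori}. So minimality and the lifting of torsion show that $E/Z(E)$ has no involution. In other words:
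\begin{quote}
$(*)$\quad if $\bb E<\bb H$ is full and reductive, then every $2$-element of $E$ is central in $\bb E$.
\end{quote}

The definable hull of a $2$-torus is connected and divisible. So if a $2$-torus of $H$ centralizes a nontrivial subgroup $A\leq H$, and $\bb E=C(A)\oo$ is reductive, then the hull lies in $E$. By $(*)$ the $2$-torus is then central in $\bb E$.

There is no nontrivial $2$-unipotent subgroup in a linear group of characteristic not $2$. So by Fact \ref{f:BC}(a), an involution $i$ of $H$ lies in a maximal $2$-torus $Q$ of $H$. By the previous paragraph $Q$ is central in $C(i)\oo$, and so is every $2$-torus of $H$ that centralizes $i$. Hence every such $2$-torus is contained in $Q$.

\begin{claim}
The involution $i$ normalizes a maximal $2$-torus $Q'\neq Q$ of $H$.
\end{claim}

The group $C(i)\oo$ has a full maximal torus. This is a maximal torus of $\bb H$, and its definable group contains the central subgroup $Q$. By the conjugacy in Lemma \ref{lem:tori}, the definable group of every full maximal torus of $\bb H$ contains a maximal $2$-torus of $H$.

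By Fact \ref{f:Vust} and density, there is $g\in H$ such that $x=i\cdot i^g$ is semisimple and $x^2\neq1$. Then $\bb M=C(x)\oo$ is proper, full and reductive, and its maximal tori are maximal in $\bb H$. So $M$ contains a maximal $2$-torus $Q'$ of $H$. By $(*)$ it is the only maximal $2$-torus of $M$. As $i$ inverts $x$, it normalizes $M$ and hence $Q'$. Since $Q'$ centralizes $x$ and $i$ does not, $Q'\neq Q$.

\begin{claim}
The group $C(i)\oo$ is a torus.
\end{claim}

Let $w$ be an involution of $Q'$ commuting with $i$. Then $Q'$ is central in $C(w)\oo$. The group $\bb D=C(i,w)\oo$ is full and reductive, and it centralizes both $Q$ and $Q'$. If $\bb D\neq1$, it has a nontrivial full maximal torus $\bb A$. Both $Q$ and $Q'$ are then central in $C(A)\oo$. This is impossible, since distinct maximal $2$-tori do not commute.

So $w$ acts on $C(i)\oo$ with finitely many fixed points. The map $c\mapsto c^{-1}c^w$ on this group is therefore dominant, and $w$ inverts it. Being abelian and reductive, it is a torus.

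\begin{claim}
Some Borel subgroup of the algebraic group $\bb H$ contains $C(i)\oo$ and an element of $H$ that does not centralize $C(i)\oo$.
\end{claim}

Every root of $\bb H$ with respect to the maximal torus $C(i)\oo$ takes the value $-1$ at $i$. So no sum of two roots is a root, and $\bb H$ is a product of copies of $\PGL_2(L)$. The simple group $H$ embeds densely in one of them. By Fact \ref{f:MP}, $H\cong\PGL_2(k)$ with $k$ an algebraically closed subfield of $L$.

Thus $C_H(i)$ has a subgroup $S_0\cong k^\times$ of index $2$, which normalizes a subgroup $U_0\cong k^+$ with $U_0=[S_0,U_0]$. By Lemma \ref{lem:CN}(a), $S_0$ is dense in $C(i)\oo$. The solvable group $S_0U_0$ has no nontrivial finite quotient. So its closure is connected and solvable, and the claim follows.

\medskip

We now return to the original subgroup $\bb H\leq\bb G$. Taking preimages, and using Lemma \ref{lem:tori}, we obtain a Borel subgroup $\bb B$ of $\bb H$, a full maximal torus $\bb S$ of $\bb B$, and an element $u\in H\cap\bb B$ not centralizing $\bb S$. Then $\bb V=[u,\bb S]$ is a nontrivial full subgroup of $R_u(\bb B)$.

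Choose a cocharacter $\lambda$ of $\bb S$ which is positive on the roots of $\bb B$. Then $\bb V$ lies in the unipotent group
\[ \bb U(\lambda)=\{g\in\bb G:\lim_{a\to0}\lambda(a)g\lambda(a)^{-1}=1\}, \]
which is normalized by $C_{\bb G}(\bb S)$. By Corollary \ref{cor:cent} and Lemma \ref{lem:tori}, the group $C_{\bb G}(\bb S)=C_{\bb G}(S)$ contains a full maximal torus $\bb T$ of $\bb G$. The $T$-conjugates of $\bb V$ generate a full subgroup of $\bb U(\lambda)$. It is normalized by $T$, and hence by $\bb T$.
\end{proof}

\begin{corollary}\label{cor:parabolic}
There is a proper parabolic subgroup $\bb P$ such that $\bb P$ and $R_u(\bb P)$ are full.
\end{corollary}

\begin{proof}
Let $\bb T$ be as in Proposition \ref{prop:unip}, and let $\bb U$ be maximal among the full unipotent subgroups normalized by $\bb T$. Then $\bb P=N_{\bb G}(\bb U)\oo$ is full by Lemmas \ref{lem:CN}(b) and \ref{lem:tori}. By Proposition \ref{prop:radical}, $R_u(\bb P)$ is full. So $R_u(\bb P)=\bb U$ by maximality, and Fact \ref{f:BT} applies.
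\end{proof}

\subsection{The field}

\begin{proposition}\label{prop:line}
There are an algebraically closed subfield $K\leq L$ and a morphism of $L$-varieties $f:L\to\bb G$ such that $f(K)$ is an infinite connected definable subgroup of $G$.
\end{proposition}

\begin{proof}
Let $\bb P$ be as in Corollary \ref{cor:parabolic}, and let $\bb Z$ be the last nontrivial term of the lower central series of $R_u(\bb P)$. It is full by Lemma \ref{lem:gen}. We follow the two cases of Fact \ref{f:ABS}.

\smallskip\noindent\emph{Case (a).}
The solvable radical $\sigma$ of $P$ lies in $Z(\bb M)R_u(\bb P)$. So it acts on the vector group $\bb Z$ by scalars, through a character $\chi$. By Proposition \ref{prop:radical}, $\chi(\sigma\oo)$ is infinite. Let $Z_0$ be a minimal infinite definable $\sigma\oo$-invariant subgroup of $Z$. By Fact \ref{f:field}, the subring $K\leq L$ generated by $\chi(\sigma\oo)$ is an algebraically closed field, and $Z_0=Kz$ for some $z\in\bb Z$. Take $f(a)=az$.

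\smallskip\noindent\emph{Case (b).}
Let $\bb T$ be a full maximal torus of $\bb P$, and write $\gamma_1=2\alpha+\beta$ and $\gamma_2=3\alpha+2\beta$. Let $Z_0$ be a minimal infinite definable $T$-invariant subgroup of $Z$. If $Z_0$ lies in one of the two root subgroups, then $T$ acts on it by scalars and we conclude as in case (a). Suppose it does not.

Since $\gamma_1,\gamma_2$ form a basis of the root lattice, $T$ acts faithfully on $Z_0$. By Fact \ref{f:field}, it generates a definable algebraically closed field $F$ of endomorphisms of $Z_0$. The two coordinates give field embeddings $\chi_1,\chi_2:F\to L$ that extend $\gamma_1|_T$ and $\gamma_2|_T$. As $\rk T=2\eps\geq\rk Z_0=\rk F$, we have $T=F^\times$.

Let $t\in T$ have order $8$. Then $t$ lies in the subfield with nine elements, so $\chi_2(t)=\chi_1(t)^e$ with $e\in\{1,3\}$. In both cases $\delta=e\gamma_1-\gamma_2$ is a root, namely $-(\alpha+\beta)$ or $3\alpha+\beta$, and $\delta(t)=1$. Two independent roots of $G_2$ span a sublattice of index at most $3$, so only $\pm\delta$ are trivial on $t$. Hence the connected center of $C_{\bb G}(t)\oo$ is $\bb S=(\ker\delta)\oo$. Applying Corollary \ref{cor:cent} twice, we see that $\bb S$ is full.

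The ring homomorphisms $\chi_2$ and $a\mapsto\chi_1(a)^e$ agree on the infinite definable subgroup $S\leq F^\times$. By Fact \ref{f:field}, applied to a minimal infinite definable $S$-invariant subgroup of $F^+$, the subring generated by $S$ is an infinite definable subfield of $F$. So it equals $F$. Thus $\delta$ is trivial on $T$, contradicting the density of $T$ in $\bb T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Let $K$ and $f$ be as in Proposition \ref{prop:line}. Since $G$ is simple, Zilber's indecomposability theorem gives $G=f(K)^{g_1}\cdots f(K)^{g_m}$ for some $g_1,\dots,g_m\in G$. So there is a morphism $\varphi:L^m\to\bb G$ with $\varphi(K^m)=G$. The relations
\[ \varphi(a)=\varphi(b) \qquad\text{and}\qquad \varphi(a)\varphi(b)=\varphi(c) \]
are given by polynomial equations over $L$. Expanding the coefficients in a $K$-basis of $L$, we see that on $K^m$ they are given by polynomial equations over $K$. Hence $G$ is isomorphic to a group interpretable in the pure field $K$, and Fact \ref{f:Weil} concludes the proof.
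\end{proof}

\section{Degenerate type}\label{sec:deg}

In degenerate type, a nontrivial Weyl group requires unipotent torsion. The following lemma turns unipotent subgroups into involutions, without passing through bad fields.

\begin{lemma}\label{lem:real}
Let $(G,\bb G)$ be a dense pair. If $G$ has a nontrivial connected definable subgroup $U$ consisting of unipotent elements of $\bb G$, then $G$ has an involution.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:CN}(a), $\rk u^G=\eps\dim u^{\bb G}$ for every $u\in G$. Let $U_1$ be a generic definable subset of $U$ on which this rank has a constant value $d$. By Fact \ref{f:Lusztig}, the definable set $U_1^G$ lies in a finite union of conjugacy classes of $\bb G$ of dimension $d/\eps$. So it has rank at most $d$, by Proposition \ref{prop:LP}. Since it is a union of $G$-classes of rank $d$, there are only finitely many of these.

As $U$ is connected, one of these classes meets $U$ in a generic subset, and so does its inverse. Hence there are $1\neq u\in U$ and $g\in G$ with $u^g=u^{-1}$. Either $u$ is an involution, or $g$ has order $2$ in $N_G(C_G(u))/C_G(u)$. In the second case we lift torsion.
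\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be an infinite simple group of finite Morley rank which is isomorphic to a subgroup of $\GL_n(L)$ for some field $L$. Then either $G$ is an algebraic group over an algebraically closed field, or all of the following hold:
\begin{enumerate}[(i)]
\item $G$ has no involutions;
\item $G$ has no unipotent torsion, and its Weyl group is trivial;
\item the Borel subgroups of $G$ are abelian, divisible and conjugate.
\end{enumerate}
\end{theorem}

\begin{proof}
We may take $L$ algebraically closed. As $G$ is infinite and simple, its closure in $\GL_n(L)$ is connected and not solvable. So it has a simple adjoint quotient $\bb G$, in which $G$ embeds densely. Thus $(G,\bb G)$ is a dense pair.

Suppose that $G$ is not algebraic. Theorem \ref{thm:inv} gives (i). By Lemma \ref{lem:real}, no nontrivial connected definable subgroup consists of unipotent elements.

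A nontrivial $q$-unipotent subgroup contains an infinite elementary abelian $q$-group. In a linear group this forces $q$ to be the characteristic of $L$, and then all $q$-elements are unipotent. So $G$ has no unipotent torsion, and (ii) follows from Fact \ref{f:BC}(b).

Let $B$ be a Borel subgroup of $G$. Since there is no unipotent torsion, $B/B'$ is divisible. So the solvable group $B$ has no nontrivial finite quotient, and $\ov B$ is connected. By the Lie--Kolchin theorem $B'$ consists of unipotent elements. As it is definable and connected, it is trivial. Thus $B$ is abelian and divisible.

A Borel subgroup has finite index in its normalizer, so $C_G(B)\oo=N_G(B)\oo=B$. By Lemma \ref{lem:CN}(a),
\[ \rk B=\eps\dim C_{\bb G}(B)\geq\eps\dim\ov B, \]
and hence $\ov B$ is full. By Lemma \ref{lem:CN}(b), $\ov B$ has finite index in its own normalizer. A closed connected abelian subgroup with this property is a Cartan subgroup, that is, a maximal torus of $\bb G$. So $B$ is the definable group of a full maximal torus, and Lemma \ref{lem:tori} gives the conjugacy in (iii).
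\end{proof}

The last paragraph also shows that, in the second alternative,
\[ \rk G=(h+1)\rk B, \]
where $h$ is the Coxeter number of $\bb G$.

Recall that a \emph{bad group} is a connected nonsolvable group of finite Morley rank whose proper connected definable subgroups are nilpotent.

\begin{corollary}\label{cor:minimal}
A linear minimal connected simple group of finite Morley rank is either $\PSL_2(K)$ with $K$ algebraically closed, or a bad group with abelian Borel subgroups and trivial Weyl group.
\end{corollary}

\begin{proof}
If the group is algebraic, its proper parabolic subgroups are solvable, so it is $\PSL_2(K)$. Otherwise Theorem \ref{thm:main} applies, and every proper connected definable subgroup lies in a Borel subgroup.
\end{proof}

In particular, a degenerate type group with a nontrivial Weyl group as in \cite{BD}, or a simple group in one of the nonalgebraic odd type configurations of \cite{DJ}, would have no nontrivial finite-dimensional representation over any field.

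\end{document}
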